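\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,mathtools,enumitem}
\usepackage[a4paper,margin=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\sH}{\mathsf H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title[Anisotropic sessile drops under gravity]
{Hopf--Nitsche-type theorem and uniqueness for\\ anisotropic sessile drops under gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}
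\subjclass[2020]{53A10, 53C42, 49Q10, 76B45}
\keywords{anisotropic mean curvature, sessile drop, gravity, Hopf's theorem, stability}

\begin{document}

\begin{abstract}
We classify anisotropic capillary disks in a half $3$-space under gravity. For every smooth elliptic integrand, every partial wetting coefficient and every volume, there is exactly one convex equilibrium drop up to horizontal translation, and it is stable. Every immersed equilibrium disk whose normal never points straight down is one of these drops. No symmetry is assumed, and the drops may overhang. We also show that they are the only stable drops of genus zero, and the only stable drops of any topology when the Bond number is at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

Hopf \cite{Hopf} showed that an immersed sphere of constant mean curvature in $\bR^3$ is round. Nitsche \cite{Nitsche} carried the argument over to free boundary disks, and it also applies to capillary disks \cite{RS}. These theorems describe weightless drops. For a drop resting on a table under gravity, the mean curvature is an affine function of the height, and the classical theory uses other tools. Wente \cite{Wente} proved by reflection that an embedded drop is rotationally symmetric. Finn \cite{Finn80} analyzed the resulting ordinary differential equation and proved that there is exactly one drop of each volume and contact angle.

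Let $F:\bS^2\to(0,\infty)$ be smooth and elliptic, that is, $A_F:=D^2F+F\Id>0$. The Cahn--Hoffman map $\Phi(\xi)=DF(\xi)+F(\xi)\xi$ parametrizes the boundary of a convex body $W$. A surface with unit normal $\nu$ has anisotropic normal $\nu_F=\Phi(\nu)$ and anisotropic mean curvature $H_F=\tr(d\nu_F)$. Fix
\[
 g>0,\qquad -F(E_3)<\omega_0<F(-E_3).
\]
A region $U\subset\bR^3_+=\{x_3>0\}$ with free surface $\Sigma=\overline{\partial U\cap\bR^3_+}$ and wetted region $\Omega\subset\partial\bR^3_+$ has energy
\[
 \cE(U)=\int_\Sigma F(\nu)\dd A+\omega_0\abs\Omega+g\int_Ux_3\dd x,
\]
where $\nu$ points outward. Critical points at fixed volume satisfy
\begin{equation}\label{eq:EL}
 H_F=\lambda-gx_3\quad\text{on }\Sigma,\qquad
 \inner{\nu_F}{-E_3}=\omega_0\quad\text{on }\partial\Sigma,
\end{equation}
for a constant $\lambda$, the \emph{pressure}. A \emph{capillary immersion} is a smooth immersion of a compact oriented surface that satisfies \eqref{eq:EL}, with $x_3>0$ in the interior and $x_3=0$ on the boundary. A \emph{drop} is a bounded region whose free surface is an embedded capillary surface. It is \emph{weakly stable} if the second variation of $\cE$ at fixed volume is nonnegative.

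For $g=0$ the model solutions are the homothetic copies of the Wulff cap
\[
 W_+=W\cap\{x_3\geq-\omega_0\},\qquad\text{of height }\ell:=F(E_3)+\omega_0,
\]
see \cite{Winterbottom}. Building on the anisotropic Hopf theorem of Koiso and Palmer \cite{KP}, Lu and Xia \cite{LX} recently proved that there are no other immersed disks. The same rigidity holds for embedded surfaces \cite{JWXZ} and for weakly stable ones \cite{GX}.

For $g>0$ the problem was studied by Avron, Taylor and Zia \cite{ATZ}, who solved it in the plane. In $\bR^3$ there is in general no explicit solution, no reflection, and no reduction to an ordinary differential equation. Baer \cite{Baer} proved convexity and, for smooth integrands, uniqueness of minimizers when anisotropic symmetrization applies. This requires the horizontal sections of $W$ to be homothetic.

Our main result treats all smooth elliptic integrands.

\begin{theo}\label{thm:main}
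Let $F$, $\omega_0$ and $g$ be as above.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $V>0$ there is a convex drop $K_V$ of volume $V$ whose free surface has positive Gauss curvature up to the boundary. It is weakly stable and depends smoothly on $V$. Its pressure is a decreasing diffeomorphism from $(0,\infty)$ onto $(\sqrt{2g\ell},\infty)$.
\item Every capillary immersion of the closed disk whose normal omits the value $-E_3$ is an embedding onto the free surface of a horizontal translate of some $K_V$.
\end{enumerate}
In particular, $K_V$ is the only convex drop of volume $V$ up to horizontal translation.
\end{theo}

Part (ii) assumes neither embeddedness nor stability, and it allows the normal to point below the horizontal. Some restriction on the normal is to be expected: already for $F\equiv1$ the profile of a sessile drop continues past inclination $\pi$ into self-intersecting loops, see \cite[Chapter~3]{Finn86}.

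For stable drops no restriction on the normal is needed. Define the Bond number by
\[
 \mathrm{Bo}:=g\ell\,(V/\abs{W_+})^{2/3}.
\]
For $F\equiv1$ and $\omega_0=0$ it equals $gR^2$, where $R$ is the radius of the half-ball of volume $V$.

\begin{theo}\label{thm:stable}
Let $U$ be a weakly stable drop of volume $V$. If its free surface has genus zero, or if $\mathrm{Bo}\leq2$, then $U$ is a horizontal translate of $K_V$.
\end{theo}

\begin{theo}\label{thm:min}
For every $V>0$, $\cE$ has a minimizer among sets of finite perimeter and volume $V$. Every minimizer is a horizontal translate of $K_V$, provided one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mathrm{Bo}\leq2$;
\item for some $v\in\bR^3_+$, all outer normals $\xi$ of $W$ at points with $x_3\geq-\omega_0$ satisfy $\inner\xi v\geq0$;
\item $W$ has two distinct vertical planes of symmetry.
\end{enumerate}
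If $F$ is only the support function of a convex body, for example a polytope, and $\mathrm{Bo}\leq2$, then there is a convex minimizer.
\end{theo}

One case is left open. We do not know whether a minimizer can have positive genus when (a), (b) and (c) all fail. By Theorem~\ref{thm:stable}, this is the only way in which it could differ from $K_V$.

Theorem~\ref{thm:min} concerns the gravitational case of Almgren's question whether equilibrium crystals in a convex potential are convex. For that question see \cite{McCann} in the plane, \cite{FM} for small volumes, \cite{DG} for connectedness, and \cite{Large} for large volumes in confining potentials. The uniqueness theorems of G\'alvez and Mira \cite{GM} and Bastos \cite{Bastos} take a transitive family of solutions as a hypothesis. Under gravity no such family is given, and most of our work goes into constructing one.

\medskip
\noindent\textbf{Idea of the proof.}
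Let $\omega$ be the height of $\nu_F$ above the base of the Wulff cap, and let $\zeta=\lambda x_3-gx_3^2/2$. We use three maximum principles, all special to surfaces.

First, $\omega-\zeta/2$ is a supersolution of an elliptic equation. Second, $\omega-\zeta$ is conjugate to the horizontal angle of the normal. These two functions are in the spirit of the $P$-functions of Payne and Philippin \cite{PP}. Together with a constant rank argument, they keep a Wulff cap strictly convex while gravity is switched on.

Third, on a convex drop the variation of $H_F^2$ at fixed normal solves an elliptic equation whose zeroth-order term has the good sign. This gives nondegeneracy and the monotonicity of the volume. It also shows that exactly one convex drop matches a given normal and a given admissible value of $H_F$.

As in \cite{GM}, we then subtract the second fundamental form of the matching drop from that of the given disk. The difference is a pseudo-holomorphic quadratic differential that is real on the boundary, so it vanishes.

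For Theorem~\ref{thm:stable} we adapt the nodal domain argument of \cite{RS,AS}. Positive genus is excluded with the test function of \cite{BdC,GX}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:pre} fixes notation, and Section~\ref{sec:max} proves the maximum principles. Section~\ref{sec:family} constructs the convex drops, and Section~\ref{sec:hopf} completes the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:stable} and~\ref{thm:min} are proved in Section~\ref{sec:stable}. The appendices contain the compactness and size estimates used in Section~\ref{sec:family}.

\section{Preliminaries}\label{sec:pre}

We write $x=(x',z)$ and $\xi=(\xi',\xi_3)$. A function $\phi$ on $\bS^2$ is identified with its one-homogeneous extension. Put
\[
 r(\phi)=D^2\phi+\phi\Id,\qquad \phi_3=\partial\phi/\partial\xi_3,\qquad e=E_3-\xi_3\xi .
\]
Then $r(\phi)$ is a Codazzi tensor, $D\phi_3=r(\phi)e$, and $De=-\xi_3\Id$.

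Let $y_0$ be the point of height $-\omega_0$ on the segment from $\Phi(-E_3)$ to $\Phi(E_3)$. Replacing $F$ by $F-\inner{y_0}{\cdot}$ and $\omega_0$ by $0$ changes neither $\cE$ nor \eqref{eq:EL}. A shear $(x',z)\mapsto(x'+zc,z)$, applied to both $W$ and the surface, preserves energy, volume and height. So we may assume that $\omega_0=0$ and that $\Phi(\pm E_3)$ are vertical. The interior of $W$ then contains the open vertical segment between these two points, so
\begin{equation}\label{eq:axis}
 \inner{\Phi(\xi)'}{\xi'}>0\qquad\text{for }\xi\neq\pm E_3 .
\end{equation}
Set
\[
 A=A_F,\qquad \omega=F_3\leq\ell,\qquad \cC=\{\omega\geq0\}\subset\bS^2,\qquad W_0=W\cap\{z=0\}.
\]
Since $D\omega=Ae$, the function $\omega$ increases northward along meridians. Thus $\cC$ is a smooth closed disk around $E_3$ that omits $-E_3$.

Let $X$ be a capillary immersion of $\Sigma$. We write $S=d\nu$, $H=H_F=\tr(AS)$ and $\zeta=\lambda z-gz^2/2$, and we evaluate $A$, $\omega$, $e$ at $\nu$. Then
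\begin{equation}\label{eq:basic}
 \nabla z=e,\quad \nabla e=-\nu_3S,\quad \nabla\omega=SAe,\quad
 \nabla\zeta=He,\quad \nabla H=-ge .
\end{equation}
A point is \emph{horizontal} if $\nu=\pm E_3$ there. At other points put
\[
 \nu'=\rho(\cos\theta,\sin\theta),\qquad \tau=(-\sin\theta,\cos\theta,0),\qquad J=\nu\times\cdot\,,
\]
with $\rho>0$. Then $e=\rho J\tau$ and $\rho\nabla\theta=S\tau$.

On $\partial\Sigma$ we have $z=\omega=0$. So $e\neq0$ points inward, $\tau$ is the positive unit tangent, and $\nabla\omega$ is parallel to $e$. Hence
\begin{equation}\label{eq:kappa}
 SAe=\kappa_1e,\qquad AS\tau=\kappa_0\tau,\qquad \kappa_0+\kappa_1=\lambda
 \qquad\text{on }\partial\Sigma .
\end{equation}
The Gauss map sends $\partial\Sigma$ into $\partial\cC$. It therefore has a degree $d_+$ over the interior of $\cC$ and a degree $d_-$ over the complement of $\cC$. These satisfy
\begin{equation}\label{eq:degree}
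 d_++d_-=\chi(\Sigma),\qquad d_+-d_-=\frac1{2\pi}\int_{\partial\Sigma}\dd\theta .
\end{equation}
The first identity is the Poincar\'e--Hopf theorem for the tangential part of a generic vector near $E_3$. The second computes the jump of the degree across $\partial\cC$.

For a horizontal unit vector $a$ put $\nu_a=\inner\nu a$. Since $d(\nu_F\times dX)=H\nu\dd A$, any immersion with $z=\omega=0$ on the boundary satisfies
\begin{equation}\label{eq:horizontal}
 \int_\Sigma(H+gz-\lambda)\nu_a\dd A=0 .
\end{equation}
For a drop $U$ of volume $V$, the vertical component gives
\begin{equation}\label{eq:vertical}
 gV=\lambda\abs\Omega-\int_{\partial\Omega}\inner{\nu_F}{n}\dd s,\qquad n=(\cos\theta,\sin\theta,0).
\end{equation}
Put $P=\int_\Sigma F(\nu)$, $M=\int_Uz$ and $\cG=P+gM-\lambda V$. A drop is a critical point of $\cG$. Horizontal and vertical dilations give
\begin{equation}\label{eq:virial}
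 2\cG=\int_\Sigma\inner{\nu_F'}{\nu'}=\lambda V-2gM .
\end{equation}
It follows that
\begin{equation}\label{eq:virial2}
 3\lambda V=2P+4gM,\qquad \int_\Sigma\omega\nu_3=\cG+gM .
\end{equation}
The support function of $W_+$ is at most $F$ and vanishes at $-E_3$. So the Wulff inequality gives
\begin{equation}\label{eq:wulff}
 P\geq3\abs{W_+}^{1/3}V^{2/3},
\end{equation}
with equality for Wulff caps.

The second variation of $\cG$ is $Q(u)=Q(u,u)$, where
\begin{gather*}
 Q(u,v)=-\int_\Sigma u\,Lv+\int_{\partial\Sigma}u\,Bv,\\
 Lu=\Div(A\nabla u)+\bigl(\tr(AS^2)-g\nu_3\bigr)u,\qquad
 Bu=-\rho^{-1}\bigl(\inner{A\nabla u}{e}+\kappa_1\nu_3u\bigr).
\end{gather*}
For $g=0$ see \cite{GX}; gravity adds the term $g\nu_3$. Weak stability means that $Q(u)\geq0$ whenever $\int_\Sigma u=0$.

The variation of $H+gz$ under a normal velocity $u$ is $-Lu$. Apply this to $X+t\bar\nabla\phi(\nu)$, where $\bar\nabla$ is the Euclidean gradient, and to $(1+t)X$. With \eqref{eq:kappa} we obtain
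\begin{equation}\label{eq:jacobi}
 \begin{aligned}
 L\phi(\nu)&=\tr\bigl(SAS\,r(\phi)\bigr)-g\phi_3,& B\phi(\nu)&=-\rho^{-1}\kappa_1\phi_3,\\
 L\inner X\nu&=H-gz,& B\inner X\nu&=0 .
 \end{aligned}
\end{equation}
In particular, $L\nu_a=0$, $B\nu_a=0$ and $L\nu_3=-g$.

Finally, consider the following problem for a function $h$ on $\cC$, with $g\geq0$:
\begin{equation}\label{eq:support}
 r:=r(h)>0,\qquad \tr(Ar^{-1})+gh_3=\lambda\ \text{ in }\cC,\qquad h_3=0\ \text{ on }\partial\cC .
\end{equation}
The boundary condition is oblique, since $e$ is transverse to $\partial\cC$. A solution gives a capillary immersion $X=\bar\nabla h$ with $\nu=\xi$, $S=r^{-1}$ and $z=h_3$.

The height increases northward along meridians. So each level curve of $z$ meets each meridian once, and it is a convex plane curve. Its support function $k(\theta,z)$ satisfies
\begin{equation}\label{eq:slope}
 \partial_zk=-\xi_3/\abs{\xi'},
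\end{equation}
which decreases in $z$. Hence $X$ is the free surface of a convex drop. We call such drops \emph{strictly convex}.

The eigenvalues of $AS$ lie in $(0,H)$, so $Hr>A$. Integrating $D\omega=Ae$ and $D\zeta=Hre$ along meridians gives
\begin{equation}\label{eq:upper}
 \omega\leq\zeta\qquad\text{on a strictly convex drop.}
\end{equation}

\section{Three maximum principles}\label{sec:max}

We shall repeatedly use a two-dimensional fact. If $a$ is positive definite and $T$ is symmetric with $\tr(aT)=0$, then $(aT)^2$ is a nonnegative multiple of the identity. Therefore
\begin{equation}\label{eq:conformal}
 \abs{Tv}\geq c\abs T\abs v\qquad\text{for all }v,
\end{equation}
where $c>0$ depends only on the ellipticity of $a$. In this section $\Sigma$ is connected.

\begin{lemm}\label{lem:P}
If the normal of a capillary immersion omits $-E_3$, then $H>0$ and $\omega\geq\zeta/2$. Consequently, $\nu$ maps the interior of $\Sigma$ into the interior of $\cC$, $z\leq4\ell/\lambda$, and $\kappa_1\geq\lambda/2$ on $\partial\Sigma$.
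\end{lemm}

\begin{proof}
At a highest point we have $\nu=E_3$ and $S\geq0$, so $\min H\geq0$. If $\min H=0$, then $v=\max z-z\geq0$ solves $\tr(A\nabla^2v)=g\nu_3v$. The strong maximum principle then gives $v\equiv0$, which is absurd. Thus $H>0$.

Put $f=\omega-\zeta/2$, $R=\frac H2A^{-1}$ and $T=S-R$. Then $\tr(AT)=0$ and $\nabla f=TAe$. The bundle $T\Sigma$ with its connection is the pullback of $T\bS^2$ by $\nu$, so
\[
 \nabla_iR_{jk}=-\tfrac g2e_i(A^{-1})_{jk}+S_i^lD_lR_{jk},
\]
where $D$ acts with $H$ frozen. The tensor $R_i^lD_lR_{jk}$ is totally symmetric, by the Codazzi equation of a rescaled Wulff shape. The Codazzi equation for $S$ now gives
\[
 \nabla_iT_{jk}-\nabla_kT_{ij}=\tfrac g2\bigl(e_i(A^{-1})_{jk}-e_k(A^{-1})_{ij}\bigr)+O(\abs T).
\]
Differentiating $\tr(AT)=0$ gives $A^{ij}\nabla_kT_{ij}=O(\abs T)$. Hence
\[
 A^{ij}\nabla_iT_{jk}=-\tfrac g2e_k+O(\abs T).
\]
Using $\nabla e=-\nu_3S$ and $\tr(ATAS)=\tr((AT)^2)$, we find
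\[
 \tr(A\nabla^2f)=-\tfrac g2\inner{Ae}e-\nu_3\tr\bigl((AT)^2\bigr)+O(\abs T\abs e).
\]
Where $\nu_3\geq0$, the middle term is nonpositive. Where $\nu_3<0$, the hypothesis bounds $\abs e$ from below, so this term is $O(\abs T\abs e)$. By \eqref{eq:conformal},
\[
 \tr(A\nabla^2f)\leq C\abs{\nabla f}.
\]
Since $f=0$ on $\partial\Sigma$, we conclude that $f\geq0$.

The remaining assertions follow from $\zeta=z(\lambda+H)/2$, from $\omega\leq\ell$, and from $\nabla f=(\kappa_1-\lambda/2)e$ on $\partial\Sigma$.
\end{proof}

\begin{lemm}\label{lem:Psi}
On any capillary immersion put $\Psi=\omega-\zeta$. Away from horizontal points,
\begin{equation}\label{eq:conjugate}
 \nabla\Psi=-\rho^2JA\nabla\theta,\qquad
 \Div(\rho^2A\nabla\theta)=0,\qquad
 \Div\Bigl(\frac{A\nabla\Psi}{\rho^2\det A}\Bigr)=0 .
\end{equation}
At a horizontal point, $\nabla\Psi=0$ and $\nabla^2\Psi=\nu_3\det S\,\adj A$. On $\partial\Sigma$, $\Psi=0$ and $\nabla\Psi=-\kappa_0e$.
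\end{lemm}

\begin{proof}
By \eqref{eq:basic},
\[
 \nabla\Psi=(SA-H)e=-\adj(SA)e=-JASJ^{-1}e .
\]
The relations $e=\rho J\tau$ and $S\tau=\rho\nabla\theta$ give the first identity in \eqref{eq:conjugate}. The other two say that $d\Psi$ and $d\theta$ are closed. At a horizontal point $e=0$, so $\nabla^2\Psi=\nu_3\adj(SA)S=\nu_3\det S\,\adj A$. The boundary formula follows from \eqref{eq:kappa}.
\end{proof}

\begin{lemm}\label{lem:range}
If $\Sigma$ is a disk and $\nu$ omits $-E_3$, then $H^2>2g(\ell-\omega)$ on $\Sigma$. In particular, $\lambda>\sqrt{2g\ell}$.
\end{lemm}

\begin{proof}
We have $H^2+2g\omega=\lambda^2+2g\Psi$. If $\Psi$ attains its minimum at a horizontal point, the claim follows, because $\omega=\ell$ and $H>0$ there.

Otherwise the strong maximum principle for \eqref{eq:conjugate} shows that the minimum is attained on $\partial\Sigma$. Then $\Psi\geq0$, so $\kappa_0\leq0$. Along the boundary this gives
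\[
 \rho\dd\theta(\tau)=\kappa_0\inner{A^{-1}\tau}\tau\leq0 .
\]
But $d_-=0$, so \eqref{eq:degree} gives $\int_{\partial\Sigma}\dd\theta=2\pi$, a contradiction.
\end{proof}

\begin{lemm}\label{lem:linear}
Let $h$ solve \eqref{eq:support} with $g\geq0$, and put $a=SAS$. Suppose that
\[
 \tr\bigl(a\,r(u)\bigr)=gu_3\ \text{ in }\cC,\qquad u_3=c_0\ \text{ on }\partial\cC,
\]
where $c_0$ is a constant. If $c_0=0$, then $u$ is a linear function of $\xi'$. If $c_0>0$, then $0<Hu_3\leq\lambda c_0$.
\end{lemm}

\begin{proof}
Put $w=Hu_3$ and $N=H\,r(u)-gu_3\,r$. Since $\tr(ar)=H$ and $DH=-g\,re$, we have
\[
 \tr(aN)=0,\qquad Dw=Ne .
\]
Both $r$ and $r(u)$ are Codazzi tensors. Substituting $r(u)=(N+gu_3r)/H$, we get
\begin{align*}
 D_iN_{jk}-D_kN_{ij}
 &=H_i\,r(u)_{jk}-H_k\,r(u)_{ij}-g\bigl((u_3)_i\,r_{jk}-(u_3)_k\,r_{ij}\bigr)\\
 &=-\frac{2g^2u_3}{H}\bigl((re)_i\,r_{jk}-(re)_k\,r_{ij}\bigr)+O(\abs N).
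\end{align*}
Contract this with $a^{ij}e^k$. Note that $rar=A$, that $a^{ij}D_kN_{ij}=O(\abs N)$, and that $a^{ij}N_{jk}D_ie^k=-\xi_3\tr(aN)=0$. We obtain
\[
 \tr(aD^2w)=\frac{2g^2}{H^2}\inner{(Hr-A)e}{e}\,w+O(\abs N\abs e).
\]
By \eqref{eq:conformal} the error is $O(\abs{Dw})$. Since $Hr>A$, the function $w$ solves
\[
 \tr(aD^2w)+\inner b{Dw}=cw
\]
with $b$ bounded and $c\geq0$. Its boundary value is $\lambda c_0$.

If $c_0>0$, the weak and strong maximum principles give the claim. If $c_0=0$, then $w\equiv0$, and $N\equiv0$ by \eqref{eq:conformal}. Thus $r(u)=0$ and $u_3=0$.
\end{proof}

\section{The family of convex drops}\label{sec:family}

\begin{prop}\label{prop:exist}
Problem \eqref{eq:support} has a smooth family of solutions $h_{\lambda,g}$, defined for $\lambda>0$ and $0\leq g<\lambda^2/(2\ell)$, with $h_{\lambda,0}=2F/\lambda$.
\end{prop}

\begin{proof}
By the scaling $h_{\lambda,g}=\lambda^{-1}h_{1,g/\lambda^2}$, we may take $\lambda=1$. We remove horizontal translations by requiring $Dh(E_3)=0$. For such $h\in C^{3,\alpha}(\cC)$ with $r(h)>0$ and $h_3|_{\partial\cC}=0$, and for $p\in\bR^2$, put
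\[
 \mathcal N(h,p,g)=\tr\bigl(A\,r(h)^{-1}\bigr)+gh_3-1+\inner p{\xi'} .
\]
By \eqref{eq:horizontal}, every zero of $\mathcal N$ has $p=0$.

At a solution, the linearization of \eqref{eq:support} is an oblique problem of Fredholm index zero \cite[Chapter~6]{GT}. By Lemma~\ref{lem:linear}, its kernel consists of the linear functions of $\xi'$. By \eqref{eq:horizontal}, its range is orthogonal to these functions with respect to $\dd A$. So the derivative of $\mathcal N$ in $(h,p)$ is invertible, and every solution lies on a locally unique smooth branch. The solutions are smooth by elliptic regularity.

Let $[0,g_1)$ be the maximal interval of the branch starting from $2F$, and suppose that $g_1<1/(2\ell)$. Along the branch $d\cG/dg=M$, because each drop is critical for $\cG$. On $[g_1/2,g_1)$, Lemma~\ref{lem:size} gives
\[
 M\leq C(1+\abs{\partial\Omega})\leq C'(1+\cG).
\]
By Gronwall's inequality, $\cG$ and $\abs{\partial\Omega}$ stay bounded. Lemma~\ref{lem:compact} then gives a limiting solution at $g_1$. The branch continues through it, a contradiction.
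\end{proof}

From now on $g>0$ is fixed. Put $\lambda_\infty=\sqrt{2g\ell}$ and $h_\lambda=h_{\lambda,g}$ for $\lambda>\lambda_\infty$. Let
\[
 \sH(\lambda,\xi)=\lambda-g(h_\lambda)_3(\xi)
\]
be the anisotropic mean curvature of this drop at the point with normal $\xi$.

\begin{prop}\label{prop:monotone}
We have $0<\sH\,\partial_\lambda\sH\leq\lambda$. For each $\xi\in\cC$, every number greater than $\sqrt{2g(\ell-\omega(\xi))}$ equals $\sH(\lambda,\xi)$ for exactly one $\lambda>\lambda_\infty$.
\end{prop}

\begin{proof}
Differentiating \eqref{eq:support} in $\lambda$ shows that $u=\xi_3/g-\partial_\lambda h_\lambda$ satisfies the hypothesis of Lemma~\ref{lem:linear}, with $c_0=1/g$. Since $gu_3=\partial_\lambda\sH$, the first assertion follows.

Next, $\sH^2=\lambda^2-2g\zeta$. So Lemma~\ref{lem:P} and \eqref{eq:upper} give
\[
 \lambda^2-4g\omega\leq\sH^2\leq\lambda^2-2g\omega .
\]
Letting $\lambda\to\lambda_\infty$ and $\lambda\to\infty$ proves the second assertion.
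\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(i)}]
Let $V(\lambda)$ be the volume and $\Omega_\lambda$ the wetted region of the drop given by $h_\lambda$.

\emph{Monotonicity.} By Proposition~\ref{prop:monotone}, $\zeta=(\lambda^2-\sH^2)/(2g)$ is nondecreasing in $\lambda$ at each fixed $\xi$. Both $\zeta$ and $\omega$ vanish on $\partial\cC$, and the ratio of their inward derivatives is $\lambda/\kappa_1$. Hence $\kappa_0/\lambda=1-\kappa_1/\lambda$ is nondecreasing in $\lambda$. It is at most $1/2$ by Lemma~\ref{lem:P}.

Along the boundary, $\nu_F$ parametrizes $\partial W_0$ and $d\nu_F=\kappa_0\,dX$. So at equal normals, the radius of curvature of $\partial(\lambda\Omega_\lambda)$ is $\lambda/\kappa_0$ times that of $\partial W_0$. Therefore
\[
 \lambda\Omega_\lambda=W_0+C_\lambda,
\]
where $C_\lambda$ is a convex set whose radii of curvature are nonincreasing in $\lambda$. In particular, $\abs{C_\lambda}$ is nonincreasing.

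The integral in \eqref{eq:vertical} is twice the mixed area of $\Omega_\lambda$ and $W_0$. Thus \eqref{eq:vertical} becomes
\[
 g\lambda V(\lambda)=\abs{C_\lambda}-\abs{W_0}.
\]
It follows that $V'\leq-V/\lambda<0$, and that $V\to0$ as $\lambda\to\infty$.

Suppose that $V$ stays bounded as $\lambda\to\lambda_\infty$. Then so does $\cG$, by \eqref{eq:virial}. Lemmas~\ref{lem:size} and~\ref{lem:compact} give a strictly convex drop of pressure $\lambda_\infty$, contrary to Lemma~\ref{lem:range}. Hence $V$ is a decreasing diffeomorphism from $(\lambda_\infty,\infty)$ onto $(0,\infty)$. This defines $K_V$.

\emph{Stability.} Fix $\lambda$ and let gravity increase from $0$ to $g$ along the family of Proposition~\ref{prop:exist}. By \eqref{eq:jacobi} and Lemma~\ref{lem:linear}, the kernel of $Q$ is always the two-dimensional space spanned by the $\nu_a$. So the index of $Q$ is constant.

The initial Wulff cap is minimizing by \eqref{eq:wulff}, so its index is at most one. The index is exactly one, because $\nu_a$ changes sign and so is not a first eigenfunction.

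Finally, $\psi=-\partial_\lambda h_\lambda$ satisfies $L\psi=1$, $B\psi=0$ and $\int_\Sigma\psi=-V'>0$. Thus $Q(\psi)<0$, and the $Q$-orthogonal complement of $\psi$ is $\{u:\int_\Sigma u=0\}$. Since the index is one, $Q\geq0$ on this complement.
\end{proof}

\section{The Hopf differential argument}\label{sec:hopf}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,\textup{(ii)}]
Let $X$ be a capillary immersion of the disk $\Sigma$, with pressure $\lambda$, whose normal omits $-E_3$. By Lemmas~\ref{lem:P} and~\ref{lem:range} and Proposition~\ref{prop:monotone}, there is a unique smooth function $\Lambda:\Sigma\to(\lambda_\infty,\infty)$ with
\begin{equation}\label{eq:Lambda}
 \sH(\Lambda,\nu)=H .
\end{equation}
On $\partial\Sigma$ we have $\Lambda=\lambda$.

Since $\partial_\lambda\sH>0$, the formula
\[
 R\bigl(\sH(\mu,\xi),\xi\bigr)=r(h_\mu)(\xi)^{-1}
\]
defines a smooth tensor $R(\eta,\xi)$. It is the shape operator, at the normal $\xi$, of the convex drop that has $H_F=\eta$ there. On $\Sigma$ put
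\[
 T=S-R(H,\nu).
\]
Then $\tr(AT)=0$. By \eqref{eq:basic},
\[
 \nabla_i\bigl(R(H,\nu)\bigr)_{jk}=-ge_i\,\partial_\eta R_{jk}+S_i^lD_lR_{jk}.
\]
The same formula holds on each convex drop, where $S=R$. The Codazzi equation on those drops shows that $-ge_i\,\partial_\eta R_{jk}+R_i^lD_lR_{jk}$ is totally symmetric at every $(\eta,\xi)$. Consequently,
\begin{equation}\label{eq:codazzi}
 \nabla_iT_{jk}-\nabla_kT_{ij}=O(\abs T)\qquad\text{on }\Sigma .
\end{equation}

Equip $\Sigma$ with the metric $g_F=\inner{A^{-1}\cdot}{\cdot}$. Identify it conformally, and smoothly up to the boundary, with the closed unit disk in a complex variable $w$. Since $T$ is $g_F$-trace-free, $T=\operatorname{Re}(\phi\dd w^2)$ for a smooth function $\phi$. By \eqref{eq:codazzi},
\[
 \phi_{\bar w}=\beta\phi,\qquad \beta\in L^\infty .
\]
Apply \eqref{eq:kappa} to $X$ and to the drop of pressure $\lambda$. It shows that $\inner{TAe}\tau=0$ on $\partial\Sigma$. The vector $Ae$ is $g_F$-orthogonal to $\tau$. Hence $w^2\phi$ is real on $\abs w=1$.

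We now use the similarity principle \cite{Vekua}. The Cauchy transform of $\beta$ is a H\"older continuous solution of $s_{\bar w}=\beta$. After subtracting a holomorphic function that is H\"older continuous on the closed disk, we may assume that $s$ is real on $\abs w=1$. Then $w^2\exp(-s)\phi$ is holomorphic, continuous on the closed disk, and real on its boundary. So it is constant, and it vanishes at $0$. Thus $T\equiv0$.

Differentiate \eqref{eq:Lambda}, using $D\sH=-gR^{-1}e$ and $S=R$. This gives $\partial_\lambda\sH\,\nabla\Lambda=0$, so $\Lambda\equiv\lambda$ and $S=r(h_\lambda)^{-1}>0$. The Gauss map is therefore a covering of $\cC$, and hence a diffeomorphism. The map $X-\bar\nabla h_\lambda(\nu)$ has zero differential, and it is horizontal on $\partial\Sigma$. This proves (ii).

The free surface of a convex drop is a disk whose normal omits $-E_3$. So the last assertion of the theorem follows.
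\end{proof}

\section{Stable drops and minimizers}\label{sec:stable}

\begin{lemm}\label{lem:courant}
The free surface of a weakly stable drop is connected and has nonempty boundary. Each $\nu_a$ has exactly two nodal domains, and it changes sign on every boundary component.
\end{lemm}

\begin{proof}
A closed component would satisfy $\int H\nu_3=0$. But $\int(\lambda-gz)\nu_3$ is $\pm g$ times the volume it encloses, so there are no closed components.

Each boundary component is a closed plane curve with normal $n$, so $\nu_a$ changes sign on it. Hence $Q$ has a negative eigenvalue on each component of $\Sigma$. Weak stability allows at most one negative eigenvalue. So $\Sigma$ is connected and $\nu_a$ is a second eigenfunction. Courant's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
\emph{Genus zero.} Regard $\Sigma$ as a domain in a sphere. We claim that $\nu_a$ and $\nabla\nu_a$ have no common zero $q$.

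Suppose that $q$ is an interior point. By the Hartman--Wintner theorem \cite{HW}, at least four sectors of alternating sign meet at $q$. Take two positive sectors adjacent to the same negative one, and join them within the positive nodal domain. The resulting Jordan curve through $q$ separates two negative sectors, contrary to Lemma~\ref{lem:courant}.

Suppose that $q\in\partial\Sigma$. Near $q$ we have $\nu_a=\pm\rho\sin(\theta-\theta(q))$, so $\nabla\theta(q)=0$. By Lemma~\ref{lem:Psi}, $\theta$ solves $\Div(\rho^2A\nabla\theta)=0$ with zero conormal derivative. It is not locally constant, by unique continuation for $\nu_a$. Reflect the equation as in \cite[Appendix~B]{LX}. In suitable boundary coordinates, $\theta-\theta(q)$ then has leading term $c\operatorname{Re}w^m$ with $c\neq0$ and $m\geq2$.

So, after replacing $a$ by $-a$ if necessary, three consecutive sectors at $q$ have signs $+,-,+$. Join the positive ones within the interior of the positive nodal domain. The resulting Jordan curve separates the negative sector from the rest of the boundary component through $q$. That component also contains points where $\nu_a<0$. This contradicts Lemma~\ref{lem:courant} and proves the claim.

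Wherever $\nu_a=0$, the vector $a$ is tangent and $\nabla\nu_a=Sa$. The claim therefore gives $S\tau\neq0$ at non-horizontal points and $\det S\neq0$ at horizontal points. By Lemma~\ref{lem:Psi}, $\nabla\Psi$ is nonzero and normal along $\partial\Sigma$. Its zeros are exactly the horizontal points, and each has index $+1$. So the number of horizontal points equals $\chi(\Sigma)\leq1$.

A highest point is horizontal and has $\nu=E_3$. Thus $\Sigma$ is a disk, $\nu$ omits $-E_3$, and Theorem~\ref{thm:main} applies.

\emph{Positive genus.} It remains to exclude genus $\gamma\geq1$ when $\mathrm{Bo}\leq2$. Let $b$ be the number of boundary components. Each is an embedded plane curve, so $\abs{d_+-d_-}\leq b$ by \eqref{eq:degree}. Therefore
\[
 2d_\pm\leq\chi(\Sigma)+b=2-2\gamma\leq0 .
\]
Consequently,
\begin{equation}\label{eq:topological}
 \int_\Sigma F\det(AS)=d_+\int_{\cC}F\det A+d_-\int_{\bS^2\setminus\cC}F\det A\leq0 .
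\end{equation}
Put $t=P/(3V)$ and $u=F(\nu)-t\inner X\nu$, so that $\int_\Sigma u=0$. By \eqref{eq:jacobi} and \eqref{eq:virial2},
\begin{align*}
 Q\bigl(F(\nu)\bigr)&=-\int_\Sigma F\bigl(H^2-2\det(AS)-g\omega\bigr),\\
 Q\bigl(F(\nu),\inner X\nu\bigr)&=-\int_\Sigma F\,(2H-\lambda),\\
 Q\bigl(\inner X\nu\bigr)&=-3\lambda V+8gM=-2P+4gM .
\end{align*}
Also $\lambda=2t+4tgM/P$. Combining these identities gives
\[
 Q(u)=2\int_\Sigma F\det(AS)+\int_\Sigma F\bigl(g\omega-(H-2t)^2\bigr)-2t^2P-4gt^2M .
\]
By \eqref{eq:topological}, $Q(u)<(g\ell-2t^2)P$. By \eqref{eq:wulff}, $t^2\geq(\abs{W_+}/V)^{2/3}$. So $\mathrm{Bo}\leq2$ implies $Q(u)<0$, contrary to weak stability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
\emph{Existence and regularity.} Let $I(V)$ be the infimum of $\cE$ at volume $V$. Horizontal dilation by $s>1$ multiplies the volume by $s^2$. By \eqref{eq:axis}, it multiplies the energy by less than $s^2$. So a set of volume $v\in(0,V)$ has energy greater than $vI(V)/V$.

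A minimizing sequence has bounded perimeter and bounded $M$. After horizontal translations, a subsequence converges in $L^1_{\mathrm{loc}}$ to a set $U$ of volume $v>0$. Cutting off the part that escapes to infinity gives
\[
 I(V)\geq\cE(U)+(V-v)I(V)/V .
\]
Hence $v=V$, and $U$ is a minimizer.

By the usual volume-fixing variations and density estimates, every minimizer is bounded and almost minimizing for the anisotropic area. In $\bR^3_+$ the free surface of such a set is a $C^{1,\alpha}$ surface with boundary, has no singular points, and satisfies Young's law. See \cite{SSA} for the interior and \cite{DM15,DM17} for the boundary. It is smooth by Schauder theory. Thus every minimizer $U$ is a weakly stable drop.

Case (a) now follows from Theorem~\ref{thm:stable}. In the other two cases it suffices to show that $\Sigma$ has genus zero.

\emph{Case \textup{(b)}.} After a shear, $v=E_3$. Then $\omega<0$ on the open lower hemisphere, so $F(p,0)\leq F(p,-1)$ for all $p\in\bR^2$. Let $f(x')$ be the length of the vertical section of $U$ over $x'$, and put $U^*=\{0<z<f(x')\}$.

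Over almost every $x'$ with $f>0$, the surface $\Sigma$ has finitely many sheets. Their area vectors are $(p_i,\epsilon_i)$ with $\epsilon_i=\pm1$, where $\sum p_i=-\nabla f$ and $\sum\epsilon_i\in\{0,1\}$. If the last sum is $0$, replace one $\epsilon_i=-1$ by $0$. In both cases, subadditivity of $F$ gives
\[
 F(-\nabla f,1)\leq\sum F(p_i,\epsilon_i).
\]
The singular part of $-Df$ is the push-forward of $\nu'\dd A$ restricted to $\{\nu_3=0\}$, and subadditivity applies to it as well. So $P(U^*)\leq P(U)$.

Also $M(U^*)<M(U)$ unless $U^*=U$. Thus $U$ is a subgraph and $\nu_3\geq0$. Since $L\nu_3=-g<0$, we have $\nu_3>0$ in the interior. So the interior of $\Sigma$ is a graph over a plane domain, and it has genus zero.

\emph{Case \textup{(c)}.} Let $a$ be the normal of one of the two planes of symmetry. Choose a parallel plane that bisects the volume of $U$. Doubling either half by reflection gives two sets of volume $V$ whose mean energy is at most $\cE(U)$. Both are therefore minimizers, and so they are smooth. By unique continuation, $U$ is symmetric in the bisecting plane. We may assume that the bisecting planes for both symmetries contain the origin.

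The function $\nu_a$ is odd under the reflection and has two nodal domains. It is positive where $\inner Xa$ is largest. So it has the sign of $\inner Xa$ everywhere. A horizontal point therefore lies on both planes. At such a point, $a$ is an eigenvector of $S$ by symmetry, and $\inner{Sa}a>0$ by Hopf's lemma. This holds for two independent directions, so $S>0$ there.

Every zero of $e$ thus has index $+1$, and there is at least one. Hence $\chi(\Sigma)\geq1$, and $\Sigma$ is a disk.

\emph{Nonsmooth integrands.} Translate $W$ so that $\omega_0=0$ and $F>0$. Choose smooth elliptic $F_j\to F$ uniformly, and volumes $V_j\to V$ with Bond numbers at most $2$. The corresponding minimizers are convex and have bounded perimeter. After horizontal translations, a subsequence converges to a convex body of volume $V$. Since $F_j/F\to1$ uniformly, the minimal energies converge to $I(V)$. The limit is a minimizer by lower semicontinuity.
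\end{proof}

\appendix

\section{Compactness of convex drops}

\begin{lemm}\label{lem:compact}
Let $K_j$ be strictly convex drops with $\lambda_j\to\lambda>0$, $g_j\to g>0$ and bounded $\abs{\partial\Omega_j}$. After horizontal translations, a subsequence converges smoothly to a strictly convex drop.
\end{lemm}

\begin{proof}
The heights are bounded by Lemma~\ref{lem:P}. The right side of \eqref{eq:slope} is bounded above on $\cC$, so the diameters are bounded.

The bodies do not collapse. Indeed, $\kappa_0\leq\lambda_j/2$ shows that $\Omega_j$ contains a translate of $2W_0/\lambda_j$. By \eqref{eq:upper}, the height is at least $\ell/\lambda_j$.

The eigenvalues of $AS$ lie in $(0,\lambda_j)$, and the boundary normals lie in $\partial\cC$. So the free surfaces are covered by graphs over disks or half-disks of uniform size, with uniform $C^2$ bounds. As in \cite[Section~3]{LX}, these graphs solve a uniformly elliptic equation in divergence form with a conormal boundary condition. Schauder estimates for the tangential derivatives, together with the equation, give bounds of all orders.

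A subsequence thus converges smoothly to a convex drop with $S\geq0$, $\Psi\leq0$ and $\nu\in\cC$. By Lemma~\ref{lem:P}, $H>0$ and $\kappa_1\geq\lambda/2$.

The function $\Psi$ cannot vanish on a collar of $\partial\Sigma$, since $\theta$ would then be constant there. Hopf's lemma for \eqref{eq:conjugate} therefore gives $\kappa_0>0$. So $S>0$ near $\partial\Sigma$.

In the interior we use the constant rank argument of \cite{CF,KL}. Locally $\Sigma$ is the graph of a convex function $v$ with
\[
 a^{ij}(Dv)v_{ij}=f(x,v)>0,
\]
where $f$ is affine. Put $\varphi=\det D^2v$, and write $\sim$ for equality modulo $O(\varphi+\abs{D\varphi})$. At a given point, rotate so that $v_{12}=0$ and $v_{11}\geq v_{22}$. Then $v_{11}$ is bounded below, so $v_{22}\sim0$ and $v_{22i}\sim0$.

Differentiating the equation twice in $x_2$ gives $a^{ij}v_{ij22}\sim0$. Also
\[
 \varphi_{ij}\sim v_{11}v_{22ij}-2v_{12i}v_{12j}.
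\]
Hence $a^{ij}\varphi_{ij}\leq C(\varphi+\abs{D\varphi})$. By the strong maximum principle, the zero set of $\det S$ is open and closed in the interior of $\Sigma$. It is therefore empty.

The Gauss map of the limit is thus a diffeomorphism onto $\cC$, and the support functions converge smoothly to a solution of \eqref{eq:support}.
\end{proof}

\section{The size of the wetted region}

\begin{lemm}\label{lem:size}
Let $(\lambda,g)$ range over a compact subset of $(0,\infty)^2$. Every strictly convex drop $K$ with these parameters satisfies
\[
 \abs{\partial\Omega}\leq C(1+\cG),\qquad
 \bigl(\lambda-\sqrt{2g\ell}\bigr)M\leq C(1+\abs{\partial\Omega}),
\]
where $C$ depends only on $F$ and the compact set.
\end{lemm}

\begin{proof}
For $z\leq\ell/(2\lambda)$, inequality \eqref{eq:upper} gives $0\leq\omega\leq\ell/2$. For such normals the right side of \eqref{eq:slope} is bounded, and $\inner{\nu_F'}{\nu'}\geq c\abs{\nu'}$ by \eqref{eq:axis}. So the horizontal sections at these heights have perimeter at least $\abs{\partial\Omega}-C$. By \eqref{eq:virial} and the coarea formula,
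\[
 2\cG\geq c'(\abs{\partial\Omega}-C).
\]
This is the first inequality.

Let $\Pi$ be the vertical projection of $K$. By \eqref{eq:slope} and the height bound, $\Pi$ lies within a bounded distance of $\Omega$. Therefore
\[
 \abs\Pi\leq\abs\Omega+C(1+\abs{\partial\Omega}).
\]
Since $0\leq\omega\leq\ell$ and $\cG\geq0$, identity \eqref{eq:virial2} gives $gM\leq\ell\abs\Pi$. The Cauchy--Schwarz inequality gives $V^2\leq2M\abs\Pi$. Hence $gV\leq\sqrt{2g\ell}\,\abs\Pi$.

On the other hand, $gV\geq\lambda\abs\Omega-C\abs{\partial\Omega}$ by \eqref{eq:vertical}. Thus
\[
 \bigl(\lambda-\sqrt{2g\ell}\bigr)\abs\Pi\leq C(1+\abs{\partial\Omega}).
\]
Together with $gM\leq\ell\abs\Pi$, this proves the second inequality.
\end{proof}

\end{document}
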